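\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Cusp forms on finite covers of a generic surface]
{Multiplicity one for cusp forms on all finite covers of a generic hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a generic lattice in $\mathrm{PSL}_2(\R)$, of any signature with
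non-trivial Teichm\"uller space, together with all its subgroups of finite
index. We prove that the cusp forms with a given Laplace eigenvalue, for all
these subgroups at once, form a single irreducible real representation of the
commensurator, and that no vector in it is fixed by a cusp stabilizer. Thus every
cusp form and every multiplicity in the commensurability class is forced by
symmetry. This gives the exact cuspidal Weyl law of each finite cover, and it
contains the Phillips--Sarnak conjecture for all signatures. The proof rests on
the Stokes phenomenon of the Sturm--Liouville operators on a thin collar.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of the main results}

The subject of this paper is the point spectrum of hyperbolic surfaces of finite
area. On a cusp $\R/\Z\times[a,\infty)$ the Laplacian is the direct sum of the
Sturm--Liouville operators
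\begin{equation}\label{cuspop}
 y^2\Bigl(-\frac{d^2}{dy^2}+4\pi^2m^2\Bigr),\qquad m\in\Z .
\end{equation}
For $m\neq0$ these are, up to conjugation and an additive constant, the operators
with quadratic potentials whose zeta-determinants and Weyl asymptotics were found
by Hartmann, Lesch and Vertman \cite{HLV}. Their spectrum is discrete, whereas
$m=0$ contributes the continuous spectrum $[1/4,\infty)$. On a complete surface
the modes are coupled, and it is an old problem to decide how much of the
discrete spectrum survives.

A \emph{cusp form} for a lattice in $\GG=\mathrm{PSL}_2(\R)$ is a square
integrable eigenfunction with eigenvalue $\lambda>0$ whose zeroth Fourier
coefficient vanishes in every cusp. Every $L^2$-eigenfunction with
$\lambda\ge1/4$ is a cusp form. For a cocompact lattice, so is every non-constant
eigenfunction. Selberg showed that the cusp forms of congruence groups obey
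Weyl's law. The opposite is expected in general, cf.\ \cite{PS,Sa,Mu}.

\begin{conjecture}[Phillips, Sarnak]\label{C.PS}
In every Teichm\"uller space of non-cocompact lattices which has positive
dimension and is not that of the once punctured torus, the generic lattice has
only finitely many cusp forms.
\end{conjecture}

Colin de Verdi\`ere \cite{CdV} proved the analogue for compactly supported
perturbations of the metric. In constant curvature only finitely many parameters
are available. Here Phillips and Sarnak \cite{PS} gave a criterion for a cusp
form to dissolve, and Wolpert \cite{Wo2} and Luo \cite{Lu} obtained results which
depend on unproved bounds for multiplicities. Hillairet and Judge \cite{HJ}
dispensed with such bounds for the Neumann problem on generic hyperbolic
triangles with a cusp; these do not come from lattices. Multiplicities present
the same difficulty. Generic simplicity is known when the metric varies freely
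\cite{Uh}, and Zelditch \cite{Ze} proved that the eigenspaces of a Galois cover
are then generically irreducible, provided that the representations of the deck
group have small degree compared with the dimension.

Finite covers carry multiplicities and cusp forms which no deformation can
remove. We show that generically there are no others. Let $\Gamma_0\subset\GG$ be
a lattice, possibly cocompact and possibly with torsion, which is not a triangle
group. \emph{Generic} means outside a null and meagre subset of its
Teichm\"uller space. For generic $\Gamma_0$ the commensurator $\Lambda$ is a
lattice, and $\Lambda=\Gamma_0$ except in a few signatures
(Section \ref{s.proof}). Let $\cV_\lambda$ be the space of real functions on the
hyperbolic plane $\HH$ which are cusp forms with eigenvalue $\lambda$ for
\emph{some} subgroup of finite index in $\Lambda$. Call a representation of
$\Lambda$ \emph{regular} if no non-zero vector is fixed by the stabilizer of a
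cusp. For cocompact $\Lambda$ this is no condition.

\begin{theorem}\label{T.main}
For generic $\Gamma_0$ and every $\lambda>0$, the space $\cV_\lambda$ is either
zero or a finite dimensional, irreducible and regular real representation of
$\Lambda$.
\end{theorem}

Thus a cusp form is determined by its eigenvalue, up to linear combinations of
translates. The theorem is sharp: a regular irreducible representation with
finite image defines a Laplacian with discrete spectrum, so it occurs for
infinitely many $\lambda$.

\begin{corollary}\label{C.main}
The following holds for generic $\Gamma_0$.
\begin{enumerate}
\item Let $\Gamma'$ be any lattice commensurable with $\Gamma_0$, and let $d$ be
the dimension of the largest regular subrepresentation of
$\C[\Gamma'\backslash\Lambda]$. The number of cusp forms for $\Gamma'$ with
eigenvalue at most $T$ is
\[
 d\cdot\frac{\operatorname{area}(\Lambda\backslash\HH)}{4\pi}\,T+o(T),
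\]
and there are none if $d=0$. If $\Gamma_0$ has cusps, Weyl's law for cusp forms
fails for every such $\Gamma'$.
\item If $\Gamma_0$ has cusps and is not a once punctured torus group, then it
has no cusp forms at all. In particular Conjecture \ref{C.PS} is true. On the
once punctured torus all cusp forms are odd under the elliptic involution.
\item If $\Gamma_0\backslash\HH$ is a closed surface of genus at least three,
then every eigenspace of every finite Galois cover is an irreducible real
representation of the deck group.
\end{enumerate}
\end{corollary}

\subsection{Outline of proof and further results}

Let $\Gamma\lhd\Lambda$ be torsion free of finite index, and put
$G=\Lambda/\Gamma$ and $X=\Gamma\backslash\HH$. Let $M_\lambda$ be the space of
solutions of $\Delta u=\lambda u$ on $X$ which grow at most polynomially in the
cusps, and let $V_\lambda\subset M_\lambda$ be the cusp forms. A \emph{simple
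geodesic} of $\Lambda$ is the axis of a hyperbolic element whose translates under
$\Lambda$ are pairwise disjoint or equal.

\subsubsection{The model operator}
Following Wolpert \cite{Wo1,Wo2}, we pinch a simple geodesic $\gamma$ and follow
analytic eigenvalue branches. In the collar the operators \eqref{cuspop} are
deformed into operators depending on the length $\ell$. The rest of the surface
depends holomorphically on $\ell^2$, but the decaying solutions in the collar do
not. They are holomorphic on sectors of opening larger than $\pi$, and in the
$m$-th Fourier mode they jump by an explicit term of size $e^{-4\pi^2|m|/\ell}$
(Section \ref{s.model}).

\subsubsection{Variation formula}
On such sectors a function cannot be exponentially small unless it vanishes.
Hence a multiplicity or a cusp form which persists as $\ell$ varies also persists
when the jumps are treated as free parameters. In this way \emph{one} geometric
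parameter yields infinitely many, one for each mode. The idea is in the spirit of
Ilyashenko's use of quasi-analyticity \cite{Il} and of Ramis's density theorem
for Stokes matrices, cf.\ \cite{LR}. The resulting version of the criterion in
\cite{PS} involves symmetric bilinear forms $B^\gamma_m$ on $M_\lambda$. They are
defined in \eqref{Bm} and pair the $\pm m$-th Fourier coefficients along $\gamma$.

\begin{theorem}\label{T.var}
Let $\Lambda$ be generic in a Teichm\"uller space of positive dimension. For all
$\Gamma$, $\gamma$, $\lambda>0$ and $m\ge1$ there is a constant $c$ such that
\begin{equation}\label{var}
 B^\gamma_m(u,v)=c\int_X uv\qquad\text{for all }u\in V_\lambda,\ v\in M_\lambda .
\end{equation}
\end{theorem}

\subsubsection{Spiralling geodesics}
The second ingredient holds for individual lattices. We prove it by letting
$\gamma$ spiral towards another simple geodesic.

\begin{theorem}\label{T.sep}
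Let $\Lambda$ be a lattice which equals its commensurator and is not a triangle
group, and let $\lambda>0$. A symmetric $G$-invariant tensor
$\cK\in M_\lambda\otimes M_\lambda$ which is annihilated by all $B_m^\gamma$ is
zero.
\end{theorem}

Theorem \ref{T.main} follows from these two results by linear algebra.

\section{Generalities: Sectorial uniqueness, constant terms, and boundary distributions}

\subsection{Functions on large sectors}
For small $\alpha,\ell_0>0$, which we decrease when necessary, put
\[
 \Sigma^+=\{0<|\ell|<\ell_0,\ -\alpha<\arg\ell<\pi+\alpha\},\qquad
 \Sigma^-=e^{-i\pi}\Sigma^+ .
\]
Both sectors contain the small positive numbers. A function is \emph{moderate} if
it is $O(|\ell|^{-N})$ for some $N$. We use the following form of Watson's lemma.

\begin{lemma}\label{L.watson}
Let $f(\ell,p)$ be holomorphic and moderate for $\ell\in\Sigma^\pm$,
$|p|<|\ell|^A$. If $c>0$ and $f(\ell,e^{-c/\ell})=0$ for small $\ell>0$, then $f=0$.
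\end{lemma}

\begin{proof}
By symmetry we consider $\Sigma^+$. Write $f=\sum f_j(\ell)p^j$ and suppose that
$f_j$ is the first non-zero coefficient. By Cauchy's estimates it is moderate,
and it is $O(e^{-c/2\ell})$ for $\ell>0$. Put $\xi=(i/\ell)^{\pi/(\pi+2\alpha)}$.
For large $N$, the function $h=\xi^{-N}f_j$ is bounded on a half plane
$\Re\xi\ge\xi_0$ and decays faster than any exponential along an interior ray.
The Phragm\'en--Lindel\"of principle on both sides of the ray shows that
$e^{n\xi}h$ is bounded for every $n$, hence bounded by its supremum on
$\Re\xi=\xi_0$. Letting $n\to\infty$ gives $h=0$.
\end{proof}

We also need the \emph{Ramis--Sibuya theorem} \cite[Ch.~6]{LR}. Suppose that
finitely many sectors cover a punctured disc, and that bounded holomorphic
functions on them, with values in a Banach space, differ by $O(e^{-c/|\ell|})$ on
the overlaps. Then they have a common asymptotic expansion in powers of $\ell$ on
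proper subsectors. If this expansion is zero, the functions are exponentially
small there.

\subsection{Constant terms}
By the Maass--Selberg relations, the Cauchy data of the zeroth Fourier
coefficients of the elements of $M_\lambda$ form a Lagrangian subspace of
$(\C^2)^{\text{cusps}}$. (Green's formula shows that it is isotropic, and the
Fredholm alternative gives its dimension.) It is invariant under conjugation.
Hence $u\mapsto u_0'(1)+iu_0(1)$ induces a $G$-isomorphism
\begin{equation}\label{eis}
 M_\lambda/V_\lambda\cong\C[\text{cusps of }X].
\end{equation}

\subsection{Boundary distributions}
Write $\lambda=s(1-s)>0$ with $s\in[\frac12,1)$ or $\Re s=\frac12$. By Helgason's
theorem \cite{He}, a solution of $\Delta u=\lambda u$ on $\HH$ of at most
exponential growth is the Poisson transform
\[
 u(z)=\int\Bigl(\frac{\Im z}{|z-x|^2}\Bigr)^sT(x)\,dx
\]
of a unique distribution $T$ on $\R\cup\{\infty\}$. If $T_g$ belongs to
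$u\circ g$, then $T_{gh}(x)=|h'(x)|^{1-s}T_g(hx)$. This principal series
representation is irreducible. If $u$ is invariant under $z\mapsto e^Lz$, then
\begin{equation}\label{Texp}
 T=\sum_{\omega\in\frac{2\pi}L\Z}
 \bigl(A^+_\omega x_+^{s-1+i\omega}+A^-_\omega x_-^{s-1+i\omega}\bigr)
\end{equation}
with polynomially bounded coefficients, since no invariant distribution is
supported at $0$ or $\infty$. We write $a_t(z)=e^tz$ and $n_x(z)=z+x$.

\begin{lemma}\label{L.indep}
Let $u_1,\dots,u_n$ be such solutions, invariant under pairwise non-commensurable
lattices $\Gamma_j$, with boundary distributions $T_j$. If over some interval the
wave front set of $\sum T_j$ misses one of the two directions, then all $u_j$
vanish.
\end{lemma}

\begin{proof}
Choose a Schwartz function $\varphi\neq0$ whose Fourier transform has compact
support in the appropriate open half line. The functions
$\Phi_j(g)=\int T_{j,g}\,\varphi$ are smooth on $\Gamma_j\backslash\GG$, and
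$\sum_j\Phi_j(n_xa_{-t})\to0$ as $t\to\infty$, uniformly for $x$ in a smaller
interval $I$.

By Ratner's theorem \cite{Ra}, the closure of the diagonal orbit in
$\prod\Gamma_j\backslash\GG$ is a finite volume orbit of a connected group
containing the diagonal. Such a group is a partial diagonal, so by
non-commensurability the orbit is dense. For a dense orbit, Shah's theorem
\cite[Thm.~1.4]{Sh} says that the expanding segments $\{n_xa_{-t}:x\in I\}$
become equidistributed. Hence $\sum\Phi_j(g_j)=0$ for all $g_1,\dots,g_n$, and
each $\Phi_j$ is constant. It is also a Casimir eigenfunction with non-zero
eigenvalue, so $\Phi_j=0$. Irreducibility gives $T_j=0$.
\end{proof}

\section{The model operator on a collar}\label{s.model}

The annular cover of a closed geodesic of length $\ell$ is
\[
 Q_\ell(y)(dx^2+dy^2),\qquad Q_\ell(y)=\frac{\ell^2}{\sin^2\ell y},\qquad
 x\in\R/\Z,\quad 0<y<\pi/\ell .
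\]
For $\ell=0$ this is a cusp, with $Q_0=y^{-2}$. The coefficient $u_m(y)$ of
$e^{2\pi imx}$ in an eigenfunction solves
\begin{equation}\label{ode}
 -f''+k^2f=\lambda Q_\ell f,\qquad k=2\pi|m| .
\end{equation}
Let $W(f,g)=fg'-f'g$. Two operators act on the solutions. For $\ell>0$ we have
the reflection $Rf(y)=f(\pi/\ell-y)$. For all $\ell$ we have the half monodromy
$Hf(y)=f(e^{i\pi}y)$, by continuation along a half circle about $0$. The equation
is even and has exponents $s$, $1-s$ at $0$. So $H$ has the eigenvalues
$e^{i\pi s}$ and $-e^{-i\pi s}$, and
\begin{equation}\label{H2}
 H^2=1+\sigma H,\qquad \sigma=2i\sin\pi s .
\end{equation}
Here $\sigma$ is an entire function of $\lambda$. For $\lambda>0$ it is non-zero
and the eigenvalues of $H$ are not real. The matrix of $H$ on Cauchy data at a
fixed point is holomorphic in $\lambda$ and $\ell^2$.

For $\ell>0$ and $\Im y>0$ the potential is a power series in $e^{2i\ell y}$
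without constant term. Hence for $m\ge0$ there is a solution
$\psi_{m,\ell}=e^{-ky}(1+\sum_{j\ge1}c_je^{2ij\ell y})$. Translation by
$\pi/\ell$ multiplies it by $q^m$, where
\[
 q=e^{-2\pi^2/\ell}.
\]
Therefore
\begin{equation}\label{RH}
 R\psi_{m,\ell}=q^mH\psi_{m,\ell}.
\end{equation}
Since $\det RH=1$, the eigenvalues of $RH$ are $q^{\pm m}$. For $\lambda$ near the
positive axis, $(1\pm q^mH)\psi_{m,\ell}$ are non-zero solutions, even and odd
under $R$.

The function $\psi_{0,\ell}$ depends on $\ell y$ only. It therefore continues in
$\ell$ to both sectors $\Sigma^\pm$, and its Cauchy data at a fixed point are
moderate. For the other modes we have the following.

\begin{lemma}\label{L.stokes}
Let $\lambda$ vary in a bounded set, and fix a sufficiently large $a$. For
$m\ge1$ the solution $\psi_{m,\ell}$ extends holomorphically to $\ell\in\Sigma^+$.
\begin{enumerate}
\item Put $\chi=e^{ky}\psi_{m,\ell}$. Then $|\chi(\pm a)-1|\le\frac12$ and
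$\chi'(\pm a)=O(1)$. As $\ell\to0$, these four numbers converge, uniformly in
$m$ and $\lambda$, to those of the decaying solution
$\psi_{m,0}\in\C\sqrt y\,K_{s-1/2}(ky)$.
\item For $\ell>0$, the solution $\psi_{m,e^{i\pi}\ell}$ is a non-zero multiple of
$(1-q^{2m}H^2)\psi_{m,\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the path from $-a$ to $a$ along the upper half circle, followed by the
ray from $a$ with argument $\frac12(\frac\pi2-\arg\ell)$. Along it $\Re y$
increases, and for large $|y|$ the point $\ell y$ stays in a closed sector in the
upper half plane. Thus $\int|Q_\ell|\,|dy|\le C/a$ and
$\int|Q_\ell-Q_0|\,|dy|\to0$ as $\ell\to0$. Solve
\[
 \chi(y)=1-\lambda\int_y^\infty\frac{1-e^{-2k(y'-y)}}{2k}\,Q_\ell(y')\chi(y')\,dy'
\]
along the path by iteration. The kernel and its $y$-derivative are bounded
uniformly in $k$, which gives (1). The solution is holomorphic in $\ell$, because
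the path may be kept fixed locally. For $\ell>0$ it is the one defined above,
because both decay along the ray.

For the parameter $e^{i\pi}\ell$ the ray points into the lower half plane. So
$\psi^-=\psi_{m,e^{i\pi}\ell}$ is $e^{-ky}$ times a power series in
$e^{-2i\ell y}$, and $R\psi^-=q^mH^{-1}\psi^-$. That is, $\psi^-$ spans the
$q^m$-eigenspace of $HR$. On the other hand, let $\psi=\psi_{m,\ell}$ and
$f=(1-q^{2m}H^2)\psi=(1-q^{2m})\psi-q^{2m}\sigma H\psi$. By \eqref{RH},
$Rf=q^m(1-q^{2m})H\psi-q^m\sigma\psi$, and \eqref{H2} gives $HRf=q^mf$.
\end{proof}

For $\ell>0$ define a bilinear form on the solutions of \eqref{ode} by
\[
 b(f,g)=W(f,Hg)+W(Rf,HRg).
\]
The image in $X$ of a simple geodesic $\gamma$ and its translates consists of
disjoint closed geodesics of a common length $\ell$. Summing over them, put
\begin{equation}\label{Bm}
 B^\gamma_m(u,v)=\sum\bigl(b(u_m,v_{-m})+b(u_{-m},v_m)\bigr).
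\end{equation}

Place one of these geodesics on the imaginary axis, with $z=e^{\ell(x+iy)}$, and
let $\omega=2\pi m/\ell$. The Poisson transform of the term $x_\pm^{s-1+i\omega}$
in \eqref{Texp} is $|z|^{i\omega}f^\pm(y)$, where $f^+=Rf^-$ and
\[
 f^-(y)=\sin^s(\ell y)\int_0^\infty(1+2t\cos\ell y+t^2)^{-s}\,t^{s-1+i\omega}\,dt .
\]
The functions $f^\pm$ are even in $\omega$.

\begin{lemma}\label{L.b}
For $\lambda>0$, $f^+$ and $f^-$ form a basis in which the matrix of $b$ is
\[
 2W(f^+,f^-)\begin{pmatrix}\cosh\pi\omega&\cos\pi s\\ \cos\pi s&\cosh\pi\omega\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
Near $y=0$ the function $f^-$ is $y^s$ times a non-zero even function, so
$Hf^-=e^{i\pi s}f^-$. The eigenvalues $e^{\pm\pi\omega}$ of $RH$ are real. Hence
$f^-$ is not an eigenvector of $R$, and $f^\pm$ are independent. Write
$Hf^+=-e^{-i\pi s}f^++cf^-$. Then $c=\operatorname{tr}RH=2\cosh\pi\omega$. Now
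substitute into the definition of $b$.
\end{proof}

\section{Eigenvalue branches of a degenerating surface}

Complete $\gamma$ to a pants decomposition of the orbifold
$\Lambda\backslash\HH$. We use Fenchel--Nielsen coordinates, measuring twists as
fractions of the lengths. A \emph{ray} is obtained by varying only the length of
$\gamma$. Along a ray the covers form a family $X_\ell$, $\ell>0$.

\begin{lemma}\label{L.family}
Fix $a\ge1$. For small $\ell$, the surface $X_\ell$ is the union of cusps
$\{y\ge a\}$, collars $\{a\le y\le\pi/\ell-a\}$, and a fixed compact surface $Y$.
The metric on $Y$ extends holomorphically in $\ell^2$ to a neighbourhood of $0$.
Near $\partial Y$ it is $Q_0(dx^2+dy^2)$ or $Q_\ell(dx^2+dy^2)$ in fixed
coordinates, and the coordinates $x$ at the two ends of each collar agree.
\end{lemma}

\begin{proof}
A pair of pants, possibly with cusps or cone points, is the double of a region
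determined by three lines. In the hyperboloid model their unit normals have inner
products $-\cosh(L/2)$, $-1$ or $-\cos(\pi/n)$, according as the end is a
geodesic of length $L$, a cusp, or a cone point of order $n$. So the holonomy of
the orbifold cut along $\gamma$ is analytic in $\ell^2$ near $0$. The same holds
for the developing maps of the model metrics near the boundary, placed so that
$x=0$ lies on one of these lines. Patch these maps equivariantly with the
developing map for $\ell=0$, using a partition of unity in $\R^{2,1}$, and
project back to the hyperboloid. The pulled back metrics have the stated
properties. As the twist is fixed, the coordinates $x$ at the two ends of a collar
differ by a constant and a sign, which we absorb.
\end{proof}

In the same way one obtains analytic families of metrics, constant in the cusps,
near each point of the ray. Restrict the Dirichlet form to functions whose zeroth
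Fourier coefficients vanish high in the cusps. This defines the pseudo-Laplacian
\cite{CdV}, which has compact resolvent and includes the cusp forms among its
eigenfunctions. By \cite[VII.3.9, VII.4]{Ka} its eigenvalues lie on countably
many real analytic \emph{branches} $\lambda(\ell)$, $\ell>0$, with analytic
eigenfunctions. Results of the following type are due to Wolpert \cite{Wo1} and
Judge \cite{Ju}. We include a proof for our setting.

\begin{prop}\label{P.limit}
Every branch has a finite limit as $\ell\to0$.
\end{prop}

\begin{proof}
Put $r=\ell\cot\ell y$ and $h=r^2+\ell^2$. We may take the collars to be
$\{|r|\le\frac12\}$, with metric $h^{-1}dr^2+h\,dx^2$, the metric on the
complement being analytic in $\ell^2$. All integrals below are over the collars,
with respect to $dr\,dx$. Let $u$ be a normalized eigenfunction of the branch.
Put $\nu=\ell^2(\lambda+1)$ and
\[
 I=\int\frac{\ell^2}{h^2}|u_x|^2,\qquad
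 E=\lambda-I+\ell^2\!\int|u_r|^2\ \ge\
 \int\Bigl((h+\ell^2)|u_r|^2+\frac{r^2}{h^2}|u_x|^2\Bigr).
\]
Differentiating the Rayleigh quotient gives
$\ell\lambda'=2\ell^2\int|u_r|^2-2I+O(\ell^2\lambda)$. Hence
\begin{equation}\label{nu}
 \ell\nu'\ge2\ell^2E-C\ell^2\nu,\qquad
 \ell\nu'\ge2\nu-2\ell^2I-C\ell^2\nu .
\end{equation}
By the first inequality $\nu$ has a limit $\nu_0\in[0,\infty)$.

Let $f=u_m$ with $m\neq0$, put $n_m=\int|f|^2$, and let $I_m$ be the contribution
of $f$ to $I$. Clearly $\ell^2I_m\le k^2n_m$. Multiply the equation
$-(hf')'+k^2f/h=\lambda f$ by $\chi^2\bar f/h$, where $\chi$ is a fixed cut-off
equal to one near $r=0$. Integrating by parts and completing the square, we get
\[
 k^2\!\int\frac{\chi^2|f|^2}{h^2}\le(\lambda+1)\int\frac{\chi^2|f|^2}{h}+Cn_m .
\]
By the Cauchy--Schwarz inequality the left side is at most
$(\lambda+1)^2n_m/k^2+2Cn_m$. Thus
\begin{equation}\label{Im}
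 \ell^2I_m\le\min(k^2,\nu^2/k^2)\,n_m+e_m,\qquad e_m\ge0,\quad
 \sum e_m\le C\ell^2\nu ,
\end{equation}
and therefore
\begin{equation}\label{nu2}
 \ell\nu'\ge2\nu-2\max_{m\ge1}\min(k^2,\nu^2/k^2)-C\ell^2\nu .
\end{equation}

Suppose $\nu_0>0$. If $\nu_0$ is not one of the numbers $k^2$, then \eqref{nu2}
gives $\nu'\ge c/\ell$, which is impossible. Otherwise it gives
$\ell\nu'\ge2(\nu-\nu_0)-C\ell^2$, so that
\begin{equation}\label{nu3}
 \nu-\nu_0\le C\ell^2\log(1/\ell).
\end{equation}
Integrating $(r/h)'|f|^2=(\ell^2-r^2)h^{-2}|f|^2$ by parts and using the lower
bound for $E$ shows that $I_m\le Ck^2E/\ell$. Use this for $|m|\le N$, and
\eqref{Im} for $|m|>N$. With $N$ large and fixed we obtain
$\ell^2(\lambda-E)\le\ell^2I\le C\ell E+\nu_0/2$. So $\ell^2E\ge c\ell$, and
\eqref{nu} gives $\nu'\ge c/2>0$. This contradicts \eqref{nu3}.

Hence $\nu_0=0$. By \eqref{nu2}, $\lambda'\ge-C\ell(\lambda+1)^2$. For
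$\ell<\ell_1$ it follows that
$(\lambda(\ell)+1)^{-1}\ge(\lambda(\ell_1)+1)^{-1}-C\ell_1^2$, which is positive
once $\nu(\ell_1)$ is small. So $\lambda$ is bounded. Then $\lambda+C'\ell^2$ is
monotone, and $\lambda$ converges.
\end{proof}

\section{Stokes parameters and the variation formula}

Fix a ray and a positive branch $\lambda(\ell)$, with limit $\lambda_0\ge0$. The
spaces $V_{\lambda(\ell)}$ and $M_{\lambda(\ell)}$ are kernels of analytic
families of semi-Fredholm boundary problems on a compact core of $X_\ell$.
Outside a discrete set of $\ell$ their dimensions are therefore constant, and
they form analytic bundles which extend across this set. Let $d$ be the generic
dimension of $V_{\lambda(\ell)}$. We may assume $d\ge1$.

\subsection{The perturbed boundary problem}
Choose $a$ as in Lemma \ref{L.stokes} for a neighbourhood of $\lambda_0$. We
introduce a parameter $\eps\in\C$, which will take the place of $q$, and a
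sequence $P=(P_n)_{n\ge1}$ with finite norm $\|P\|=\sum\delta^{-n}|P_n|$. Here
$\delta>0$ is small and fixed. In the algebra defined by \eqref{H2} put
\[
 g_m(P)=\exp\Bigl(-\sum_{j\ge1}\frac{P_{mj}}jH^{2j}\Bigr)=1+O(\delta^m\|P\|),
 \qquad m\ge1 .
\]
With $S(p)=(p^n)_{n\ge1}$ we have
\begin{equation}\label{gS}
 g_m(P+S(p))=(1-p^mH^2)\,g_m(P).
\end{equation}

For $u\in H^2(Y)$ let $u_m^1,u_m^2$ denote the Cauchy data of the Fourier
coefficients at the two ends of a collar, each in its own coordinate $y$. We
identify Cauchy data at $y=a$ with solutions of \eqref{ode}. Consider the problem
\begin{equation}\label{bvp}
\begin{aligned}
 &(\Delta_\ell-\lambda)u=0&&\text{on }Y,\\
 &W(u_m,\psi_{|m|,0})=0&&\text{at the cusps, }m\ne0,\\
 &W\bigl(u^1_m\pm u^2_m,\ (1\pm\eps^{|m|}H)\,g_{|m|}\psi_{|m|,\ell}\bigr)=0
   &&\text{at the collars, }m\neq0,
\end{aligned}
\end{equation}
together with the finitely many conditions
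\begin{equation}\label{zero}
\begin{aligned}
 &u_0=u_0'=0&&\text{at the cusps},\\
 &W\bigl(u^1_0\pm u^2_0,\ (1\pm H)F\bigr)=0&&\text{at the collars}.
\end{aligned}
\end{equation}
Here $F\in\C^2$ is a set of Cauchy data. The \emph{geometric} parameters are
$\ell>0$, $\eps=q$, $P=0$ and $F=\psi_{0,\ell}$. For these, and for $\lambda$ near
the positive axis, \eqref{RH} shows that the solutions are exactly the
restrictions of the cusp forms on $X_\ell$.

Write each condition $W(u,f)=0$ in \eqref{bvp} as $u'=(f'(a)/f(a))u$. By Lemma
\ref{L.stokes}(1), if $\delta$ and $\eps$ are small compared with $e^{-4\pi a}$,
then $f'(a)/f(a)=-k+O(1)$, and this converges uniformly in $m$ as
$(\lambda,\ell,\eps,P)\to(\lambda_0,0,0,0)$ with $\ell\in\Sigma^+$. The boundary
operator is thus $\partial_y+|D_x|$ plus an operator of order zero, on the
non-zero modes. So \eqref{bvp} defines a holomorphic family of Fredholm
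operators, from $H^2(Y)$ to the sum of $L^2(Y)$ and the non-zero modes in
$H^{1/2}(\partial Y)$. It converges in norm to a fixed Fredholm operator.

Let $\cA$ be the ring of germs at $(\lambda_0,0,0,0)$ of bounded holomorphic
functions $f(\lambda,\ell,\eps,P)$, $\ell\in\Sigma^+$, such that
\begin{equation}\label{fe}
 f(\lambda,e^{i\pi}\ell,\eps,P)=f(\lambda,\ell,\eps,P+S(q^2))
\end{equation}
for $\ell>0$, and hence for $|\arg\ell|<\alpha$. It is an integral domain. By
Lemma \ref{L.stokes}(2), Lemma \ref{L.family} and \eqref{gS}, our family of
operators satisfies \eqref{fe}.

Perform the Lyapunov--Schmidt reduction with respect to the kernel and range of
the limit operator. It identifies the solutions of \eqref{bvp} with the kernel of
a finite matrix over $\cA$. The conditions \eqref{zero} add rows which are
constant or linear in $F$. Consequently the condition
\begin{equation}\label{Cd}
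 \text{\eqref{bvp} and \eqref{zero} have at least $d$ independent solutions}
\end{equation}
is the vanishing of finitely many minors $\mu_\beta$. These are binary forms in
$F$ with coefficients in $\cA$.

\subsection{Decoupling}
For $f\in\cA$ put $f^+=f$ and $f^-(\lambda,\ell,\eps,P)=f(\lambda,e^{i\pi}\ell,\eps,P)$,
$\ell\in\Sigma^-$. The next lemma applies to these pairs for each fixed $\lambda$.

\begin{lemma}\label{L.dec}
Let $f^\pm(\ell,\eps,P)$ be holomorphic and moderate for $\ell\in\Sigma^\pm$ and
$|\eps|+\|P\|<|\ell|^A$. Suppose that
$f^-(\ell,\eps,P)=f^+(\ell,\eps,P+S(q^2))$ for $\ell>0$. If $f^+(\ell,q,0)=0$ for
small $\ell>0$, then $f^+=0$.
\end{lemma}

\begin{proof}
We claim that $f^+$ vanishes at $P=S(p_1)+\dots+S(p_J)$ for all $J$ and all small
$\eps,p_i$. For $J=0$ this is Lemma \ref{L.watson}. Assume it for $J$, and take
$\eps$ and the $p_i$ to be fixed multiples of a high power of $\ell$. Then
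$f^-(\ell,\eps,P-S(q^2))=0$ for $\ell>0$. Lemma \ref{L.watson} on $\Sigma^-$
gives $f^-(\ell,\eps,P-S(p))=0$ for all small $p$, in particular for $p=0$. Hence
$f^+(\ell,\eps,P+S(q^2))=0$. Lemma \ref{L.watson} on $\Sigma^+$ and the identity
theorem give the claim for $J+1$.

Give $P_n$ the weight $n$. The part of weight $J$ of the Taylor series of $f^+$
is a polynomial in $P_1,\dots,P_J$. It vanishes when these are the power sums of
$p_1,\dots,p_J$, so it is zero. Finitely supported sequences are dense, and thus
$f^+=0$.
\end{proof}

\begin{lemma}\label{L.prep}
Let $0\ne\cD\in\cA$. There are integers $j,e\ge0$ and a holomorphic function
$\cD_0(\lambda)\not\equiv0$ such that
\[
 \eps^{-j}\ell^{-e}\,\cD^\pm=\cD_0(\lambda)+O(|\ell|)
 \qquad\text{for }\ell\in\Sigma^\pm,\ |\eps|+\|P\|<|\ell|^{e+1}.
\]
\end{lemma}

\begin{proof}
Let $f\in\cA$ be the first non-zero Taylor coefficient of $\cD$ in $\eps$, say
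that of $\eps^j$. By Lemma \ref{L.dec} it is not identically zero on $P=0$. By
\eqref{fe}, the restrictions of $f^\pm$ to $P=0$ differ by $O(|q|^2)$ on both
overlaps of $\Sigma^+$ and $\Sigma^-$. By the Ramis--Sibuya theorem they have a
common asymptotic expansion. It is non-zero, since otherwise they would be
exponentially small, hence zero by the proof of Lemma \ref{L.watson}. Let
$\ell^e\cD_0(\lambda)$ be its leading term. Finally
$\eps^{-j}\cD=f|_{P=0}+O(|\eps|+\|P\|)$.
\end{proof}

\begin{prop}\label{P.persist}
For all small $\ell>0$ outside a countable set, the following holds with $\eps=q$
and $F=\psi_{0,\ell}$. For every small $P$ there is a $\lambda$ satisfying
\eqref{Cd}, and $\lambda\to\lambda(\ell)$ as $P\to0$.
\end{prop}

\begin{proof}
Let $\mu$ be a greatest common divisor of the forms $\mu_\beta$ over the fraction
field of $\cA$, with denominators cleared. Clearing denominators in the cofactors
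and in a B\'ezout identity for them, we find $0\neq\cD\in\cA$ with this property:
wherever $\cD\ne0$, the common zeros $F\neq0$ of the $\mu_\beta$ are exactly the
zeros of $\mu$.

Suppose first that $\cD(\lambda(\ell),\ell,q,0)\not\equiv0$, and take $\ell$ where
it is non-zero. Near $\lambda=\lambda(\ell)$, $P=0$, condition \eqref{Cd} is then
the single equation $\mu(\psi_{0,\ell})=0$. For $P=0$ it has an isolated zero at
$\lambda(\ell)$, because the cuspidal spectrum is discrete. Rouch\'e's theorem
gives the assertion.

Now suppose that $\cD$ vanishes along the branch. Choose a small disc about
$\lambda_0$ such that $\cD_0\ne0$ on its boundary. By Lemma \ref{L.prep}, the
function $\eps^{-j}\cD^\pm$ has a constant number $n$ of zeros $\lambda^\pm_i$ in
this disc, counted with multiplicity, throughout the region of that lemma. For
constants $c_\beta$ consider the polynomials in $Z$
\[
 \prod_{i=1}^n\Bigl(Z-\sum_\beta c_\beta\,
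 \mu^\pm_\beta(\lambda_i^\pm,\ell,\eps,P;\psi_{0,\ell})\Bigr).
\]
Their coefficients are symmetric in the zeros, hence holomorphic. They are
moderate because $\psi_{0,\ell}$ is, and they inherit the relation required in
Lemma \ref{L.dec}.

Let $n'$ be the minimal order of vanishing at $Z=0$ over all $c$ and all
geometric parameters. By Lemma \ref{L.dec} the polynomials are divisible by
$Z^{n'}$ for all values of the parameters. Taking $c$ generic, we see that at
least $n'$ of the $\lambda_i^+$ always satisfy \eqref{Cd}. For geometric
parameters with $\ell$ outside a discrete set, exactly $n'$ of them do, and
$\lambda(\ell)$ is among these. By continuity the other $n-n'$ zeros still
violate \eqref{Cd} for small $P$. So all zeros near $\lambda(\ell)$ satisfy it.
\end{proof}

\subsection*{Proof of Theorem \ref{T.var}}
Take $\ell$ as in Proposition \ref{P.persist}, with $\dim V_\lambda=d$ for
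$\lambda=\lambda(\ell)$. Let $P_n=\eta$ and let the other entries of $P$ be zero.
Then $g_m=\exp(-\eta\frac mnH^{2n/m})$ if $m\mid n$, and $g_m=1$ otherwise. Along
a sequence $\eta\to0$ we have eigenvalues $\lambda_\eta\to\lambda$ and
$d$-dimensional spaces of solutions which converge to $V_\lambda$. So every
$u\in V_\lambda$ is a limit of solutions $u^\eta$.

Extend $u^\eta$ into the cusps by decaying solutions. Extend it into each collar
by the eigenfunction with Cauchy data $g_{|m|}^{-1}u_m^{\eta}$ at both ends,
where $g_0=1$. This is possible by \eqref{bvp} and \eqref{RH}. For
$v\in M_\lambda$, Green's formula gives
\[
 (\lambda_\eta-\lambda)\int_Xu^\eta v
 =\pm\sum W\bigl((1-g_{|m|}^{-1})u_m^\eta,\ v_{-m}\bigr),
\]
summed over all $m$ and both ends of all collars. Write
$H^{2j}=\alpha_j+\beta_jH$, so that $\beta_1=\sigma\neq0$ at $\lambda$. To first
order in $\eta$ the terms with $\alpha_j$ cancel, since $W(Rf,Rg)=-W(f,g)$. Hence
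\[
 \frac{\lambda_\eta-\lambda}\eta\int_Xu^\eta v\ \longrightarrow\
 \pm\sum_{m\mid n}\frac mn\,\beta_{n/m}\,B^\gamma_m(u,v).
\]
The choice $v=\bar u\ne0$ shows that $(\lambda_\eta-\lambda)/\eta$ converges. So
the right side is a constant multiple of $\int uv$. Induction on $n$ gives
\eqref{var}.

Condition \eqref{var} says that
$B^\gamma_m(u,v)\int u'v'=B^\gamma_m(u',v')\int uv$ for all $u,u'\in V_\lambda$
and $v,v'\in M_\lambda$. This is an analytic identity on the bundles
$V_{\lambda(\ell)}$ and $M_{\lambda(\ell)}$, and we have proved it for uncountably
many $\ell$. It therefore holds along the whole branch, outside a discrete set.

There are countably many branches. So for fixed $\Gamma,\gamma,m$, the set where
\eqref{var} fails for some $\lambda$ meets each ray in a countable set. It is the
projection of a Borel set, hence is measurable and has the Baire property. By the
theorems of Fubini and Kuratowski--Ulam it is null and meagre. Take the union
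over the countably many $\Gamma,\gamma,m$. \qed

\section{Spiralling geodesics}

In this section we prove Theorem \ref{T.sep}. Let $U=(u_1,\dots,u_n)^t$ be a
basis of $M_\lambda$. Write $\cK=\sum C_{jk}u_j\otimes u_k$ with $C$ symmetric,
and put $[\xi,\xi']=\xi^tC\xi'$. The group $\Lambda$ acts linearly on $U$ and
preserves this pairing. For pairs of vectors $A=(A^+,A^-)$ define the symmetric
form
\[
 \langle A,N\rangle_z=\cos\pi z\,\bigl([A^+,N^+]+[A^-,N^-]\bigr)
 +\cos\pi s\,\bigl([A^+,N^-]+[A^-,N^+]\bigr).
\]
By $G$-invariance all terms of \eqref{Bm} contribute equally to $B^\gamma_m(\cK)$.
By Lemma \ref{L.b} the hypothesis therefore says that, for every simple geodesic,
the coefficients \eqref{Texp} of $U$ satisfy
\begin{equation}\label{hyp}
 \langle A_\omega,A_{-\omega}\rangle_{i\omega}=0,\qquad\omega\ne0 .
\end{equation}
We must show that $C=0$.

\subsection{Passage to the limit}
Since $\Lambda$ is not a triangle group, it has two simple geodesics $\beta$ and
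$\gamma$ which cross. We use the same letters for the corresponding
$G$-invariant multicurves on $X$, and let $L$ be the length of the components of
$\beta$.

Let $T_g$ be the boundary distribution of $U\circ g$, and put
$\tau_g^\pm(t)=e^{(1-s)t}T_g(\pm e^t)$. Then
$\tau^\pm_{ga_{t'}}(t)=\tau_g^\pm(t+t')$. With
$\hat\varphi(\omega)=\int\varphi(t)e^{i\omega t}dt$, define for $\theta\in\R$
\[
 \hat\varphi_\theta(\omega)=e^{-\omega^2+i\theta\omega}(1-e^{iL\omega}),\qquad
 \hat\varphi^\sharp_\theta(\omega)=\cosh(\pi\omega)\,\hat\varphi_\theta(\omega).
\]
These test functions are finite combinations of shifted Gaussians, so they give
smooth vectors in the principal series. Hence $U^\pm_\varphi(g)=\int\tau_g^\pm\varphi\,dt$
and
\[
 \cF_\theta=\sum_\pm\Bigl([U^\pm_{\varphi_0},U^\pm_{\varphi^\sharp_\theta}]
 +\cos\pi s\,[U^\pm_{\varphi_0},U^\mp_{\varphi_\theta}]\Bigr)
\]
are smooth functions on the unit tangent bundle $\Gamma\backslash\GG$. They
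vanish on the vectors tangent to $\beta$, because of the factor $1-e^{iL\omega}$.
The integral of $\cF_\theta$ over a closed geodesic of length $\ell$ is
$\ell\sum_\omega\hat\varphi_0(\omega)\hat\varphi_\theta(-\omega)
\langle A_\omega,A_{-\omega}\rangle_{i\omega}$. By \eqref{hyp} it is zero for
every simple geodesic of $\Lambda$.

Let $\gamma_j$ be the geodesic representative of the image of $\gamma$ under the
$j$-th power of the Dehn twist about all components of $\beta$. This twist
commutes with $G$, so $\gamma_j$ again comes from a simple geodesic of $\Lambda$.
Cut $\gamma_j$ at its crossings with $\beta$. In $\HH$ each arc joins two fixed
disjoint lifts of $\beta$. As $j\to\infty$ it converges to a diagonal of the
ideal quadrilateral which they span. At distance $t$ from its middle part the arc
is within $Ce^{-t}$ of $\beta$ in the unit tangent bundle, uniformly in $j$.
Dominated convergence gives
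\begin{equation}\label{leaves}
 \sum_{g\in\cL}\int_\R\cF_\theta(ga_t)\,dt=0 .
\end{equation}
Here $\cL$ is a finite non-empty list of cosets $\Gamma g$, and $t\mapsto ga_t$
runs through the limit geodesics, with both orientations.

Choose the direction of the twist and the parametrizations so that the two lifts
of $\beta$ are $g(r,\infty)$ and $g(-1/r,0)$, with $r=r_g>0$. They are exchanged
by $w(x)=-1/x$. The list $\cL$ is invariant under $G$ and under $g\mapsto gw$, and
\[
 r_{gw}=r_g,\qquad \tau^\pm_{gw}(t)=\tau_g^\mp(-t).
\]
Expanding as in \eqref{Texp} along $g(r,\infty)$, we have
\begin{equation}\label{Tg}
 T_g(x)=\sum_{\kappa\in\frac{2\pi}L\Z}
 \Bigl(A^+_{g,\kappa}(x/r-1)_+^{s-1+i\kappa}+A^-_{g,\kappa}(1-x/r)_+^{s-1+i\kappa}\Bigr).
\end{equation}

\subsection{Mellin transforms}
By \eqref{Tg}, $\tau_g^\pm$ has an expansion as $t\to+\infty$ whose terms are
$e^{-jt}$, $j\ge0$, times $L$-periodic distributions. By symmetry the same holds
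as $t\to-\infty$. We can therefore define
\[
 M^\pm_g(z)=\int\tau_g^\pm(t)e^{zt}dt=\int_0^\infty T_g(\pm x)\,x^{z-s}dx
\]
by splitting the integral with a cut-off and continuing each half
meromorphically. The poles lie in $\Z+\frac{2\pi i}L\Z$.

For our test functions $U^\pm_\varphi(ga_t)$ decays exponentially, and its
Fourier transform is $\hat\varphi(-\omega)M^\pm_g(i\omega)$. Apply Parseval's
formula in \eqref{leaves} and vary $\theta$. This gives
$\sum_g\langle M_g(z),M_g(-z)\rangle_z=0$ for imaginary $z$, hence for all $z$.
Writing $\check N=(N^-,N^+)$, we obtain
\begin{equation}\label{MM}
 \sum_{g\in\cL}\langle M_g(z),\check M_{gw}(z)\rangle_z=0 .
\end{equation}

For large $\Re z$ the function $x_+^{z-s}$ has many derivatives at $0$, so
\eqref{Tg} may be integrated term by term. Put $b_\kappa=s+i\kappa$ and
$c=z+1-s$. Euler's integrals over $(0,r)$, $(r,\infty)$ and $(-\infty,0)$, together
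with the reflection formula, give
\[
 M_g(z)=r_g^{\,c}\sum_\kappa\mathrm B(b_\kappa,c)\,N_{g,\kappa}(z),
\]
where $\mathrm B$ is the Beta function and
\begin{equation}\label{N}
 N^+_{g,\kappa}(z)=A^-_{g,\kappa}-\frac{\sin\pi(s-z)}{\sin\pi(z+i\kappa)}A^+_{g,\kappa},
 \qquad
 N^-_{g,\kappa}(z)=-\frac{\sin\pi b_\kappa}{\sin\pi(z+i\kappa)}A^-_{g,\kappa}.
\end{equation}

Fix $z$ away from the poles, replace it by $z+j$ with $j$ even, and let
$j\to\infty$. This changes neither $N_{g,\kappa}$ nor $\langle\cdot,\cdot\rangle_z$.
We have $j^{b_\kappa}\mathrm B(b_\kappa,c+j)\to\Gamma(b_\kappa)$. Repeated
integration by parts bounds the left side by $C_N(1+|\kappa|)^{-N}$, uniformly in
large $j$, so the limit may be taken term by term. Only those $g$ with maximal
$r_g$ contribute to the leading order of \eqref{MM}. Let $\cL_0$ be the list of
these, and let $r$ be the maximum. Since the numbers $\log j$ accumulate at every
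point modulo $L$, we find that
\[
 \sum_{g\in\cL_0}\sum_{\kappa,\kappa'}\Gamma(b_\kappa)\Gamma(b_{\kappa'})\,
 e^{-i(\kappa+\kappa')t}\,\langle N_{g,\kappa}(z),\check N_{gw,\kappa'}(z)\rangle_z=0
\]
for all real $t$. The series converges absolutely.

\subsection{Separation of the modes}
Fix $\kappa\neq\kappa'$. Take the Fourier coefficient of frequency
$\kappa+\kappa'$ in the last identity, and then its residue at $z=-i\kappa$. Only
the pairs $(\kappa,\kappa')$ and $(\kappa',\kappa)$ contribute. Their
contributions are equal, as the substitution $g\mapsto gw$ shows. The residue of
$N_{g,\kappa}$ is a non-zero multiple of $A_{g,\kappa}$. Hence
\[
 \sum_{g\in\cL_0}\Bigl([\xi_g,N^+_{gw,\kappa'}(-i\kappa)]
 +[\xi'_g,N^-_{gw,\kappa'}(-i\kappa)]\Bigr)=0,
\]
where
\[
 \xi_g=\cos\pi s\,A^+_{g,\kappa}+\cosh\pi\kappa\,A^-_{g,\kappa},\qquad
 \xi'_g=\cosh\pi\kappa\,A^+_{g,\kappa}+\cos\pi s\,A^-_{g,\kappa}.
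\]
Keep $\kappa$ fixed and let $\kappa'\to\pm\infty$. By \eqref{N},
\begin{equation}\label{decay}
 \sum_{g\in\cL_0}\bigl[\xi_g-e^{\mp i\pi b_\kappa}\xi'_g,\ A^-_{gw,\kappa'}\bigr]
 =O(e^{-|\kappa'|}).
\end{equation}

For each sign consider the scalar eigenfunctions
$f_g=[\xi_g-e^{\mp i\pi b_\kappa}\xi'_g,\,U\circ gw]$. By \eqref{Tg} and
\eqref{decay}, on $x<r$ the boundary distribution of $\sum f_g$ is a Fourier
series in $\log(1-x/r)$ whose coefficients decay exponentially on one side. So
its wave front set there misses one direction.

The function $f_g$ depends only on the coset $\Lambda g$, and it is invariant
under $(gw)^{-1}\Gamma\,gw$. Since $\Lambda$ is the commensurator of $\Gamma$,
distinct cosets give non-commensurable lattices. Collecting equal terms and
applying Lemma \ref{L.indep}, we get $f_g=0$ for each $g\in\cL_0$.

The components of $U$ are linearly independent, so
$C(\xi_g-e^{\mp i\pi b_\kappa}\xi_g')=0$ for both signs. For $\lambda>0$ we have
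$\sin\pi b_\kappa\ne0$ and $\cos^2\pi s<1\le\cosh^2\pi\kappa$. It follows that
$C\xi_g=C\xi'_g=0$, and then that $CA^\pm_{g,\kappa}=0$. This holds for all
$\kappa$. By \eqref{Tg} we get $CU=0$, hence $C=0$. Theorem \ref{T.sep} is
proved. \qed

\section{Cusp forms in the commensurability class}\label{s.proof}

There are only countably many arithmetic lattices up to conjugacy. The
commensurator $\Lambda$ of any other lattice $\Gamma_0$ is a lattice
\cite[Ch.~IX]{Ma}. Up to topological type there are countably many inclusions
$\Gamma_0\subset\Lambda$. Each identifies the Teichm\"uller space of $\Lambda$
with an analytic submanifold of that of $\Gamma_0$, which is either everything or
of smaller dimension. So for generic $\Gamma_0$ the two spaces coincide, and
$\Lambda$ satisfies the conclusions of Theorems \ref{T.var} and \ref{T.sep}.

By Singerman's list \cite{Si} we then have $\Lambda=\Gamma_0$, unless the
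signature is $(2;-)$, $(1;t)$, $(1;t,t)$ or $(0;t,t,t',t')$, where
$t,t'\le\infty$. In these cases $\Gamma_0$ is normal in $\Lambda$, of index two
or four. If there are cusps, $\Lambda/\Gamma_0$ permutes them freely, except for
the once punctured torus $(1;\infty)$.

\subsection*{Proof of Theorem \ref{T.main}}
Let $\Gamma\lhd\Lambda$ be torsion free of finite index, with $V_\lambda\ne0$. We
work with real functions. Write $M_\lambda=V_\lambda\oplus E_\lambda$, where
$E_\lambda$ is the orthogonal complement of $V_\lambda$. Consider the space of
symmetric tensors
\[
 (\operatorname{Sym}^2V_\lambda)^G\oplus(V_\lambda\otimes E_\lambda)^G
 \subset\operatorname{Sym}^2M_\lambda .
\]
By Theorem \ref{T.var}, on this space every $B_m^\gamma$ is a multiple of the
functional $\cK\mapsto\int_X\cK(z,z)$. By Theorem \ref{T.sep} this functional is
injective. So the space has dimension one. It is spanned by the tensor which
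represents the inner product of $V_\lambda$.

Thus $V_\lambda$ has only one invariant symmetric form up to scalars, which means
that it is irreducible. Moreover $(V_\lambda\otimes E_\lambda)^G=0$. By
\eqref{eis} and Frobenius reciprocity, $V_\lambda$ has no non-zero vector fixed
by a cusp stabilizer.

The space $\cV_\lambda$ is the directed union of the spaces $V_\lambda$ for all
$\Gamma$. The non-zero ones are irreducible, so they all coincide. \qed

\subsection*{Proof of Corollary \ref{C.main}}
A lattice $\Gamma'$ commensurable with $\Gamma_0$ lies in $\Lambda$. Its cusp
forms are the cusp forms for $\Lambda$ with values in
$\C[\Gamma'\backslash\Lambda]$. By Theorem \ref{T.main} only the regular
constituents contribute. For these the spectrum is discrete, every eigenfunction
with $\lambda>0$ is a cusp form, and Weyl's law follows from the Selberg trace
formula \cite{Ve}. If there are cusps, the trivial representation is not regular,
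so $d<[\Lambda:\Gamma']$. This proves (1).

In the situation of (2), the cusp stabilizers of $\Lambda$ lie in $\Gamma_0$, so
no regular representation has a non-zero $\Gamma_0$-fixed vector. For the once
punctured torus, an even cusp form would be fixed by all of $\Lambda$. Finally,
(3) is Theorem \ref{T.main} with $\Lambda=\Gamma_0$, the eigenvalue zero being
simple. \qed

\end{document}
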